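\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\ric}{{\rm Ric}}
\newcommand{\Lie}{{\sf L}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\Rr}{\mathring{R}}
\DeclareMathOperator{\sech}{sech}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title{Expanding Ricci Solitons with Prescribed Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct asymptotically conical expanding gradient Ricci solitons, and
Poincar\'e--Einstein metrics, on the interior of every compact manifold of
dimension at least four that is built from handles of codimension at least two.
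This includes vector bundles of rank at least two over arbitrary closed
manifolds. Any compact manifold with boundary in these dimensions carries such
metrics after connected sum with a closed simply connected manifold.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{\bf Introduction}

An expanding gradient Ricci soliton is a complete Riemannian metric $g$
together with a function $u$ satisfying
\begin{equation} \label{gradRS}
\ric(g) + {\rm Hess}(u) + \frac{\epsilon}{2}\, g = 0
\end{equation}
for a constant $\epsilon>0$. The solutions with $u$ constant are the negative
Einstein metrics. We say that a soliton is {\em asymptotic to the cone}
$g_C = dr^2 + r^2\gamma$ over a closed manifold $(\Sigma,\gamma)$ if the
complement of a compact set can be identified with $(r_0,\infty)\times\Sigma$ so that
$|\nabla^j (g-g_C)| = O(r^{-2-j})$ for all $j \geq 0$. This paper is about the
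question of which manifolds carry such solitons.

Dancer and Wang \cite{DW}, extending work of Gastel and Kronz \cite{GK}, found an
$r$-parameter family of expanders on $\R^{d_1+1}\times M_2\times\dots\times M_r$
when $d_1>1$ and the $M_i$ are Einstein with positive scalar curvature. The
corresponding Einstein metrics are due to B\"ohm \cite{Bo}. The case $d_1=1$
was treated in \cite{BDGW}. Nienhaus and Wink \cite{NW} then allowed arbitrary
Einstein constants, and proved conical asymptotics when these are non-negative.
Related examples on flat bundles appear in \cite{GM}. Without symmetry, expanders have
been constructed from cones with non-negative curvature operator \cite{SS}, \cite{De},
on resolutions of K\"ahler cones \cite{CD}, and by degree theory in dimension
four \cite{BC}; see also \cite{BCC}. All these results need special
geometry or topology.

Here we assume no symmetry and no curvature condition. Let $\bar X$ be a compact
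connected manifold of dimension $n+1\geq 4$ with non-empty boundary. Our main result,
Theorem \ref{mainthm}, says the following.
\begin{itemize}
\item If $\bar X$ is built from handles of index at most $n-1$, then its interior carries
non-Einstein expanding gradient solitons, whose asymptotic cones realise a
non-empty open set of metrics on $\partial X$. It also carries a Poincar\'e--Einstein metric.
\item For arbitrary $\bar X$ the same holds after connected sum with a closed simply
connected manifold. In dimension four, copies of $S^2\times S^2$ suffice.
\end{itemize}
The first statement applies to every vector bundle of rank at least two over any
closed manifold, when the total dimension is at least four. So the base in \cite{DW}, \cite{NW} need not be
Einstein, the bundle need not be trivial, and the family becomes
infinite-dimensional. We do not know whether the connected sum in the second
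statement can be omitted. In dimension three there is an obstruction
(Proposition \ref{three}).

The construction has two steps. We first show that nondegenerate
Poincar\'e--Einstein metrics survive the attachment of handles. The
perturbation theory of these metrics is due to Graham--Lee \cite{GL}, Biquard
\cite{Bi} and Lee \cite{Le}. Boundary connected sums were constructed by Mazzeo and
Pacard \cite{MP}, who raised the question of higher surgeries. Along a handle we
move slowly through a family of doubly warped Einstein metrics of the type studied in
\cite{Bo}, \cite{NW}, and the key point is a pointwise curvature estimate for this
family (Lemma \ref{key}). One of its members is the black hole metric that Anderson
\cite{An} used for Dehn filling. For handles of index $n$ we also use slow
deformation of the metric on large hyperbolic spheres, an idea of Farrell--Jones
\cite{FJ} and Ontaneda \cite{On}. In the second step we replace the hyperbolic
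end by a conical one, using the higher-dimensional version of Ramos's cusped soliton
\cite{Ra}. The treatment of the gauge and of the gradient property in that step is
modelled on \cite{De} and \cite{BC}.

\section{\bf The linearised operator}

Except in Proposition \ref{three}, the dimension is $n+1\geq4$. We
scale so that $\epsilon=2n$, and for a metric $g$ and a vector field $V$ we put
\[
\E(g,V)=\ric(g)+ng-\tfrac12\Lie_Vg .
\]
Thus (\ref{gradRS}) reads $\E(g,\nabla f)=0$ with $f=-u$. On covariant $2$-tensors,
{\em not necessarily symmetric}, define
\[
P=\Delta_V+2\Rr,\qquad \Delta_V=\Delta+\nabla_V,\qquad (\Rr h)_{ij}=R_{ikjl}h^{kl},
\]
with the sign for which $\Rr g=\ric$. When no vector field is mentioned, $V=0$.
Let $\rho$ be the largest eigenvalue of the self-adjoint endomorphism $\Rr$.

Suppose the curvature operator is diagonal in an orthonormal basis $e_i\wedge e_j$, with sectional
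curvatures $K_{ij}$. Then $\Rr$ acts by $\mp K_{ij}$ on $e_i\otimes e_j\pm e_j\otimes e_i$,
and by the matrix $(K_{ij})$, with $K_{ii}=0$, on diagonal tensors. In particular $\rho=1$ on
hyperbolic space. Where $h\neq0$, with $\hat h=h/|h|$, we have
\begin{equation}\label{kato}
(\Delta_V+2\rho)|h|=\langle Ph,\hat h\rangle+
|h|\left(|\nabla\hat h|^2+2\rho-2\langle \Rr\hat h,\hat h\rangle\right)\geq-|Ph| .
\end{equation}

All our metrics are complete and of bounded geometry, and $\nabla V$ is always bounded. We call
a positive function $\phi$ a {\em barrier} on an open set $U$ if $|\nabla\log\phi|$
is bounded and $(\Delta_V+2\rho)\phi\leq-c\phi$ on $U$ for a constant $c>0$.

\begin{lemma}\label{comparison}
Let $\phi$ be a barrier on $U$ and suppose $|h|/\phi$ is bounded on $U$. If $\psi\geq0$
satisfies $(\Delta_V+2\rho)\psi\leq-|Ph|$ on $U$ and $|h|\leq\psi$ on $\partial U$,
then $|h|\leq\psi$ on $U$.
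\end{lemma}

\begin{proof}
The function $q=(|h|-\psi)/\phi$ is bounded above. Where it is positive, (\ref{kato}) gives
$\Delta_Vq+2\langle\nabla\log\phi,\nabla q\rangle\geq cq$. Let $d\geq1$ be a smooth
function with bounded gradient and Hessian that is comparable at infinity to the distance
from a point. As $|V|\leq Cd$, the operator on the left is bounded on $\log d$. If
$\sup q>0$, then for small $\tau>0$ the function $q-\tau\log d$ has an interior maximum
at which $q\geq\frac12\sup q$. There $cq\leq C\tau$, which is false for small $\tau$.
\end{proof}

We write $k=O_\infty(\psi)$ if $|\nabla^jk|\leq C_j\psi$ for all $j\geq0$, and we fix
\[
\delta=\tfrac74 .
\]
Let $\bar X$ be compact and connected, with interior $X$ and boundary defining function $x$.
A metric $g$ on $X$ will be called {\em Poincar\'e--Einstein} if $\ric(g)=-ng$ and
$g=x^{-2}\bar g+O_\infty(x^\delta)$ for a smooth metric $\bar g$ on $\bar X$. The
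conformal class of $\bar g$ on $\partial X$ is the {\em conformal infinity}. For any
$\gamma$ in this class we can choose $x$ and a collar in which
\begin{equation}\label{collar}
g=x^{-2}(dx^2+\gamma)+k,\qquad k=O_\infty(x^\delta).
\end{equation}
This is the Graham--Lee normal form \cite{GL}, \cite[Lemmas 1, 2]{MP} applied to
$x^{-2}\bar g$. That metric is Einstein up to $O(x^\delta)$, which forces $|dx|_{\bar g}=1$ on
$\partial X$ and excludes a term linear in $x$. Conversely, the conformal change formula shows that
\begin{equation}\label{approx}
\E\big(x^{-2}(dx^2+\gamma_x),0\big)=O_\infty(x^2)\qquad\text{if } \partial_x\gamma_x|_{x=0}=0,
\end{equation}
with constants depending only on local bounds for $\gamma_x$, its inverse and its derivatives.

Since $n\geq3$, we have $\sigma(n-\sigma)>2$ for all $\sigma\in(1,2)$. At the boundary
$\rho\to1$ and $x^{-\sigma}\Delta x^\sigma\to-\sigma(n-\sigma)$, so $x^\sigma$ is a barrier
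for small $x$. We call $g$ {\em nondegenerate} if the only $2$-tensor with $Ph=0$ and
$|h|\leq Cx^\sigma$ is zero. By Lemma \ref{comparison} this does not depend on
$\sigma\in(1,2)$. Hyperbolic space is nondegenerate, because $\cosh^{-\delta}$ of the distance
from a point is a barrier everywhere.

\section{\bf Warped product models}

Let $m,p\geq1$ with $m+p=n$, and let $0\leq\nu\leq1$. We consider metrics
\[
dt^2+a(t)^2g_{S^p}+b(t)^2\hat g_\nu
\]
on $\R^{p+1}\times\R^m$, where $\hat g_\nu$ is complete of constant curvature $-\nu$
(the line if $m=1$). With $\alpha=\dot a/a$, $\beta=\dot b/b$ and $\xi=p\alpha+m\beta$, the
equation $\ric=-ng$ becomes
\begin{gather}
\dot\alpha=n-\xi\alpha+(p-1)a^{-2},\qquad \dot\beta=n-\xi\beta-(m-1)\nu b^{-2},\label{ode}\\
p\,\ddot a/a+m\,\ddot b/b=n.\label{radial}
\end{gather}
We impose $a(0)=0$, $\dot a(0)=1$, $b(0)=1$, $\dot b(0)=0$. If $\nu=1$ or $m=1$, the solution is
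$a=\sinh t$, $b=\cosh t$.

\begin{lemma}\label{models}
There is a solution $a_\nu,b_\nu$ for all $t\geq0$, smooth in $(t,\nu)$, which defines a complete smooth
Einstein manifold $\M_\nu$. It has $\alpha>\beta>0$ for $t>0$. Each of $\log a_\nu-t$ and
$\log b_\nu-t$ is a smooth function of $\nu$ plus a term which, with all its derivatives in $(t,\nu)$,
is $O(e^{-2t})$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Take as unknowns $\log(a/t)$, $\log b$ and their images under $t\,d/dt$. Then (\ref{ode}) is an
analytic system with a regular singularity at $t=0$ and exponents $-1$, $2-2p$, $0$, $1-p$.
None is a positive integer, so the Briot--Bouquet theorem gives a unique solution that vanishes at $t=0$
and is analytic in $(t,\nu)$. By uniqueness it is even in $t$, so the metric is smooth.
The difference $Q$ of the two sides of (\ref{radial}) is bounded at $t=0$ and satisfies
$\dot Q=-2\xi Q$ by (\ref{ode}). Hence $Q=0$.

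The identities
\begin{align*}
(a^pb^m\beta)^{\cdot}&=a^pb^m\big(n-(m-1)\nu b^{-2}\big),\\
(a^pb^m(\alpha-\beta))^{\cdot}&=a^pb^m\big((p-1)a^{-2}+(m-1)\nu b^{-2}\big)
\end{align*}
and the initial conditions give $\alpha>\beta>0$. By (\ref{ode}), $\alpha$ is then bounded for $t \geq t_0>0$, so
the solution is global. As $\dot\beta\geq p+1-\xi\beta$, the function $\beta$ is bounded away from zero there,
and $a,b\to\infty$. Now $\dot\xi=n^2-\xi^2+o(1)$, so $\xi\to n$ and $\alpha,\beta\to1$.

The variables $(\alpha,\beta,a^{-2},\nu b^{-2})$ satisfy an autonomous system independent of $\nu$. Its
linearisation at the limit $(1,1,0,0)$ is diagonalisable with eigenvalues $-2,-2,-n,-2n$. The
trajectories and their $\nu$-derivatives therefore converge at the rate $e^{-2t}$, uniformly on the
compact interval of $\nu$. Integrating $\alpha$ and $\beta$ gives the last assertion.
\end{proof}

\begin{lemma}\label{key}
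On $\M_\nu$ we have $(\Delta+2\rho)\,b^{-m}\leq0$.
\end{lemma}

\begin{proof}
Put $w=1-\beta^2-\nu b^{-2}\leq1$. From (\ref{ode}),
\begin{equation}\label{lapb}
-b^m\Delta b^{-m}=mp+m^2w+m\nu b^{-2}.
\end{equation}
If $m=1$, this equals $n-\tanh^2t\geq2=2\rho$. So let $m\geq2$, and set
\[
\kappa=\ddot b/b-1,\qquad \mu=\alpha\beta-\ddot b/b .
\]
The second equation of (\ref{ode}) says that
\begin{equation}\label{wrel}
(m-1)w=(p+1)\kappa+p\mu .
\end{equation}
We also have $\dot\alpha=1-m\kappa/p-\alpha^2$, $\dot\beta=1+\kappa-\beta^2$ and
$\dot w=-2\beta(\kappa+w)$. Differentiating (\ref{wrel}) and the relation $\alpha\beta=1+\kappa+\mu$ gives
\[
\dot\kappa=p(\alpha-\beta)\mu-n\beta\kappa,\qquad
\dot\mu=-\big((p+1)\alpha-(p-1)\beta\big)\mu+\frac{n(p-1)}{p}\beta\kappa .
\]
At $t=0$ we have $\mu=0$ and $\kappa=(m-1)(1-\nu)/(p+1)$. If $\nu=1$, both functions vanish identically.
Otherwise, as long as $\kappa>0$, the function $a^{p+1}b^{1-p}\mu$ is non-decreasing, and hence so is $b^n\kappa$.
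Thus $\kappa,\mu\geq0$ for all $t$, and $0\leq w\leq1$. If $p=1$, then $\mu\equiv0$.

For $l\geq2$ let $\mathcal W_l$ be the diagonal algebraic curvature tensor on $\R^l\oplus\R^m$ with sectional
curvatures $m/(l-1)$ on $\R^l$, $l/(m-1)$ on $\R^m$, and $-1$ on mixed planes. On
tensors that are scalar on each summand it has eigenvalues $0$ and $l+m$. Its other eigenvalues on
$2$-tensors are among $\pm1$, $\pm m/(l-1)$, $\pm l/(m-1)$, so the largest is $l+m$.

The curvature operator of $\M_\nu$ is diagonal. Adding $1$ to its sectional curvatures gives
$m\kappa/p$ and $-\kappa$ on planes spanned by $\partial_t$ and a vector tangent to $S^p$ or $\R^m$ respectively.
It gives $-\kappa-\mu$ on the remaining mixed planes, $w$ on $\R^m$, and $m\kappa/p+m\mu/(p-1)$ on $S^p$.
So the curvature tensor is that of hyperbolic space plus $\kappa\mathcal W_{p+1}+\mu\mathcal W_p$, where
$\mathcal W_p$ acts on $\partial_t^\perp$ and is omitted if $p=1$. Therefore, by (\ref{wrel}),
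\[
2\rho\leq2+2(n+1)\kappa+2n\mu\leq2+(n+1)(m-1)w .
\]
The right-hand side is at most $mp+m^2w$. Indeed both are affine in $w$, and the inequality reads
$mp\geq2$ at $w=0$ and $p\geq1$ at $w=1$. Now compare with (\ref{lapb}).
\end{proof}

We shall also write hyperbolic space, for $0\leq p\leq n-1$ and $m=n-p$, as
\begin{equation}\label{hyp}
dt^2+\sinh^2t\,g_{S^p}+\cosh^2t\,(ds^2+e^{2s}g_{\R^{m-1}}).
\end{equation}
When $p=0$, the sphere $S^0$ labels the two sides of the hyperplane $t=0$.

\begin{prop}\label{liouville}
Consider either $\M_\nu$ with $\theta=1$, or the space $(\ref{hyp})$ with $b=\cosh t$ and
$\theta=e^{-\eta s}$, $0\leq\eta\leq2$. If $Ph=0$ and $|h|\leq Cb^{-\delta}\theta$, then $h=0$.
\end{prop}

\begin{proof}
Put $\psi=b^{-m}$ in the first case and $\psi=b^{-2}\theta$ in the second. In the second case
\[
-\psi^{-1}\Delta\psi=\big[2(p+1)+\eta(m-1-\eta)\big]\sech^2t+2(n-2)\tanh^2t .
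\]
The bracket is concave in $\eta$, and equals $2(p+1)$ at $\eta=0$ and $2(n-2)$ at $\eta=2$. So in both cases
$(\Delta+2\rho)\psi\leq0$.

For large $T$ the function $b^{-\delta}\theta$ is a barrier on $\{t>T\}$. By Lemma \ref{comparison}, the
supremum of $|h|/\psi$ equals its supremum over $\{t\leq T\}$, and so is finite. Suppose it is positive.
The isometries of the $m$-dimensional factor that multiply $\theta$ by a constant act transitively
on that factor. After applying them, rescaling and passing to a limit, we may assume that the supremum is attained.

By (\ref{kato}) and the strong maximum principle, $|h|/\psi$ is then constant, $\hat h$ is parallel, and
$\Rr\hat h=\rho\hat h$. The curvature operator is invertible for large $t$, so a parallel $2$-tensor
is a multiple of $g$. But $\Rr g=-ng$, whereas $\rho\to1$ as $t\to\infty$. This is a contradiction.
\end{proof}

Our last model is a soliton $dt^2+B(t)^2g_{\R^n}$ with $V=v(t)\partial_t$. In the rest of this section
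$\beta=\dot B/B$ and $\kappa=\ddot B/B$. The equation $\E=0$ is
\begin{equation}\label{cuspode}
\dot\beta=n-n\beta^2-v\beta,\qquad \dot v=n(1-\kappa).
\end{equation}

\begin{lemma}\label{cusp}
There is a solution on $\R$ such that $Be^{-t}-1$ and $v$ decay exponentially, with all derivatives, as
$t\to-\infty$. As $t\to\infty$ it satisfies
\[
B=c_0r\,(1+O(r^{-2})),\qquad v=nr+O(r^{-3}),
\]
where $c_0>0$ and $r-t$ is constant, and these expansions may be differentiated. Moreover $0<\beta<1$ and
\begin{equation}\label{cuspbarrier}
(\Delta_V+2\rho)B^{-\sigma}=-\big(n\sigma-(\sigma^2+2)\beta^2\big)B^{-\sigma}.
\end{equation}
In particular $B^{-3/2}$ is a barrier everywhere, and $B^{-1/2}$ is a barrier for large $t$.
\end{lemma}

\begin{proof}
The point $(\beta,v)=(1,0)$ is a saddle with eigenvalues $\frac12(-n\pm\sqrt{n^2+8n})$. Take the branch of
its unstable curve with $v>0$. Initially $\dot\beta<0$, so $0<\kappa<\beta^2<1$. From (\ref{cuspode}) we get
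\[
\dot\kappa=-v\kappa+(n-1)\beta(\beta^2-\kappa),\qquad (\beta^2)^{\cdot}=-2\beta(\beta^2-\kappa).
\]
These equations show that the inequalities persist, so the solution is global and $\dot v\geq c>0$ for $t\geq0$.

Since $v\beta=n-(n-1)\beta^2-\kappa$, we have $\beta=O(t^{-1})$. Now a solution of $\dot F=-HF+O(t^{-l})$
with $H\geq ct$ is $O(t^{-l-1})$. Applied to the equation for $\kappa$ and inductively to its derivatives, this gives
$\kappa^{(j)}=O(t^{-4-j})$. The expansion of $v$ follows. Hence $\beta=r^{-1}+O(r^{-3})$, which gives that of $B$.

The sectional curvatures are $-\kappa$ and $-\beta^2$. The eigenvalues of $\Rr$ are thus $\pm\kappa$, $\pm\beta^2$
and the roots of $z(z+(n-1)\beta^2)=n\kappa^2$, so $\rho=\beta^2$. Finally $\Delta_V\log B=n$ by (\ref{cuspode}), which
gives (\ref{cuspbarrier}).
\end{proof}

\section{\bf Perturbing approximate solutions}

A sequence $(N_i,g_i,V_i,\phi_i)$ of complete manifolds with vector fields and positive functions will be called
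{\em admissible} if the following conditions hold, with constants independent of $i$.
\begin{enumerate}
\item[(A1)] The injectivity radius is bounded below. The curvature, $\nabla V_i$ and $\nabla\log\phi_i$ are bounded, as
is each of their covariant derivatives. The functions $\phi_i$, $\phi_i|V_i|$ and $V_i(\log\phi_i)$ are bounded.
\item[(A2)] The function $\phi_i$ is a barrier outside a compact set $K_i$.
\item[(A3)] For any $q_i\in K_i$, every subsequence of $(N_i,g_i,V_i,\phi_i/\phi_i(q_i),q_i)$ subconverges smoothly to a pointed limit
$(N,g,0,\phi)$ on which $Ph=0$ and $|h|\leq\phi$ imply $h=0$.
\end{enumerate}

\begin{lemma}\label{supest}
For an admissible sequence there is a constant $C$ such that, for large $i$, every $2$-tensor with $|h|/\phi_i$ bounded satisfies
$\sup|h|/\phi_i\leq C\sup|Ph|/\phi_i$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are $h_i$ with $\sup|h_i|/\phi_i=1$ and $\sup|Ph_i|/\phi_i\to0$. Apply
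Lemma \ref{comparison} outside $K_i$, with $\psi$ a multiple of $\phi_i$. For large $i$ it shows that
$|h_i|=\phi_i$ at some $q_i\in K_i$. By interior elliptic estimates $h_i/\phi_i(q_i)$ subconverges in $C^1_{\rm loc}$ to a non-zero
tensor that contradicts (A3).
\end{proof}

We use the weighted norms $\|h\|_l=\sup_q\phi_i(q)^{-1}\|h\|_{C^{l,1/2}(B(q,1))}$. Since $V_i$ may be unbounded, we need
the following form of parabolic Schauder theory, which requires no H\"older continuity in time \cite{Lo}, \cite{KP}.

\medskip
\noindent (S) {\em Let $H$ be a bounded classical solution of $\partial_\tau H-a^{jk}\partial_j\partial_kH=F$ on
$\R^{n+1}\times(0,\tau_0]$ with zero initial value. Suppose $a$ is uniformly positive definite, and $a$ and $F$ are bounded in
$C^{l,1/2}(\R^{n+1})$ uniformly in $\tau$. Then $H$ is bounded in $C^{l+2,1/2}(\R^{n+1})$, uniformly in $\tau$, by a constant times the bound for $F$.}

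\medskip
\noindent Cutting off and interpolating gives the usual interior estimates, also for systems with scalar principal part.

\begin{prop}\label{perturb}
Let $(N_i,g_i,V_i,\phi_i)$ be admissible, with $V_i$ a gradient. Suppose that for every $l$ the norms
$\|\E(g_i,V_i)\|_l$ are finite and tend to zero. Then for large $i$ there are smooth symmetric tensors $h_i$ with
\[
\E(g_i+h_i,V_i+W_i)=0,
\]
where $W_i$ is the DeTurck vector field of $g_i+h_i$ relative to $g_i$. For every $l$ the norms
$\|h_i\|_l$ and $\|W_i\|_l$ are finite and tend to zero. The sequence $(N_i,g_i+h_i,V_i+W_i,\phi_i)$ is again admissible.
\end{prop}

\begin{proof}
We drop the index $i$. Let $a$ be uniformly positive definite and bounded in $C^{l,1/2}$. We claim that
\begin{equation}\label{schauder}
\|h\|_{l+2}\leq C\big(\|a^{jk}\nabla_j\nabla_kh+\nabla_Vh\|_l+\sup|h|/\phi\big).
\end{equation}
Let $\Phi_\tau$ be the flow of $-V$ for $-1\leq\tau\leq0$. By (A1) its derivatives are uniformly bounded, and it changes $\phi$ by
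a bounded factor. If $F=a^{jk}\nabla_j\nabla_kh+\nabla_Vh$, then
\[
\partial_\tau\Phi_\tau^*h=\Phi_\tau^*\big(a^{jk}\nabla_j\nabla_kh-F+\nabla V*h\big).
\]
This is a parabolic system for $\Phi_\tau^*h$ with bounded coefficients. The interior estimate at $\tau=0$ gives (\ref{schauder}).

Next consider $P$ as a map from the Banach space $\{\|h\|_2+\|Ph\|_0<\infty\}$ of symmetric tensors to $\{\|F\|_0<\infty\}$. Choose a
smooth compactly supported $\zeta\geq0$ with $(\Delta_V+2\rho-\zeta)\phi\leq-c\phi$ everywhere. By the maximum principle,
the Dirichlet problem for $(P-\zeta)h=F$ on any smooth bounded domain is uniquely solvable, with $|h|\leq c^{-1}\|F\|_0\,\phi$.
Exhausting $N$ and using (\ref{schauder}) shows that $P-\zeta$ is onto. It is injective by the proof of Lemma \ref{comparison}.
Multiplication by $\zeta$ is compact, so $P$ is Fredholm of index zero. By Lemma \ref{supest} and (\ref{schauder}), $P$ is
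invertible for large $i$, with inverse bounded independently of $i$.

Put $\tilde g=g+h$ and $W^k=\tilde g^{jl}(\tilde\Gamma_{jl}^k-\Gamma_{jl}^k)$, and write $\E=\E(g,V)$. Since $V$ is a gradient,
DeTurck's computation gives
\[
-2\E(\tilde g,V+W)=-2\E+Ph-\E\circ h-h\circ\E+Q(h).
\]
Here $Q(h)$ is the sum of $(\tilde g^{jk}-g^{jk})\nabla_j\nabla_kh$ and terms $\nabla h*\nabla h$ and ${\rm Rm}*h*h$ with coefficients smooth in $h$.
It does not involve $V$, because $\Lie_V\tilde g$ is affine in $h$. As $\phi$ is bounded,
\[
\|Q(h)-Q(h')\|_0\leq C(\|h\|_2+\|h'\|_2)\,\|h-h'\|_2
\]
for small $h,h'$. The contraction mapping theorem gives a solution with $\|h\|_2\leq C\|\E\|_0$. It is smooth by elliptic regularity,
and induction using (\ref{schauder}) with $a=\tilde g^{-1}$ gives $\|h\|_{l+2}\leq C_l\|\E\|_l$.

The new sequence has the same pointed limits, and satisfies (A2) with $c/2$ in place of $c$. In (A1) the only new terms not obviously bounded have
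the form $\nabla^jh*V$, and these are bounded because $\phi|V|$ is.
\end{proof}

\section{\bf Attaching handles}

\begin{thm}\label{handles}
Suppose $\bar X$ carries a nondegenerate Poincar\'e--Einstein metric. Let $1\leq m\leq n$ and $p=n-m$, and fix an embedding
$S^{m-1}\times D^{p+1}\subset\partial X$.
\begin{enumerate}
\item If $m\leq n-1$, then $\bar X\cup(D^m\times D^{p+1})$ carries a nondegenerate Poincar\'e--Einstein metric.
\item If $m=n$, let $M_i$ be closed hyperbolic $n$-manifolds of injectivity radius greater than $4i$, and let $M_i^\circ$ be $M_i$ minus
an open ball. Then for large $i$ the manifold $\bar X\cup(M_i^\circ\times D^1)$ carries such a metric.
\end{enumerate}
\end{thm}

\begin{proof}
{\em The approximate solutions.} Write $g$ in the form (\ref{collar}), and let $\gamma_\Sigma$ be the metric induced by $\gamma$ on the
attaching sphere $\Sigma=S^{m-1}$. After an isotopy of the embedding, the coordinates $y\in\R^{p+1}$ are normal coordinates for an orthonormal framing.
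Then $\gamma=\gamma_0+O(|y|)$ with $\gamma_0=\gamma_\Sigma+|dy|^2$. Near $\Sigma$ define $s,t$ by
\[
x=e^{-s}\sech t,\qquad |y|=e^{-s}\tanh t,
\]
so that $e^{-2s}=x^2+|y|^2$ and
\begin{equation}\label{tube}
x^{-2}(dx^2+\gamma_0)=dt^2+\sinh^2t\,g_{S^p}+\cosh^2t\,(ds^2+e^{2s}\gamma_\Sigma).
\end{equation}
As $s\to\infty$, the metric $g$ differs from (\ref{tube}) by $O_\infty(e^{-s})$.

Fix a non-increasing cut-off function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Remove $\{s>i+1\}$ from $X$. On
$\{i\leq s\leq i+1\}$ put
\[
g_i=x^{-2}\big(dx^2+\gamma_0+\chi(s-i)(\gamma-\gamma_0)\big)+\chi(s-i)k,
\]
and on the rest put $g_i=g$. In place of the removed set we attach $Y_i\times\R^{p+1}$, where $(Y_i,\hat g_i)$ is the union of
$[i+1,3i]\times\Sigma$ and a cap. The cap is counted as part of $\{s\geq3i\}$. Write $\chi_i=\chi(s/i-2)$.

In case (1), let $\hat g_i=ds^2+\varphi^2\gamma_\Sigma$, where $\varphi'/\varphi=\chi_i$ and $\varphi=e^s$ for $s\leq2i$. The cap is $D^m$ with
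$\varphi(3i)^2$ times a fixed metric that is a product with $\gamma_\Sigma$ near the boundary. Put $\nu=\chi_i^2$, extended by zero over the cap.

In case (2), let
\[
\hat g_i=ds^2+\chi_ie^{2s}\gamma_\Sigma+(1-\chi_i)\sinh^2s\,g_{S^{n-1}}.
\]
The cap is the complement of a ball of radius $3i$ in $M_i$. Put $\nu=1$, with $a_1=\sinh t$ and $b_1=\cosh t$.

In both cases we set
\[
g_i=dt^2+a_\nu(t)^2g_{S^p}+b_\nu(t)^2\hat g_i\qquad\text{on }Y_i\times\R^{p+1}.
\]
This agrees with (\ref{tube}) for $s\leq2i$, so $g_i$ is a smooth metric on a manifold $N_i$. Compactify $\R^{p+1}$ to a hemisphere with defining function
$\sech t$. Then $N_i$ is the interior of the manifold in the statement. By Lemma \ref{models}, $g_i$ is smoothly conformally compact up to a term of order $\delta$.
We write $b$ for $b_\nu(t)$, and for $\cosh t$ where $s\leq i+1$.

\smallskip
{\em The error.} The tensor $\E_i=\E(g_i,0)$ is supported in $\{s\geq i\}$. As $i\to\infty$, the derivatives of $\nu$ tend to zero, the sectional
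curvatures of $\hat g_i$ differ from $-\nu$ by $o(1)$, and short geodesic loops disappear, since $\Sigma$ has size at least comparable to $e^i$. So at base points with $s\geq i$ and $t$ bounded, every
pointed limit is some $\M_\nu$ or hyperbolic space. Hence $\E_i\to0$ with all derivatives, uniformly on $\{t\leq T\}$ for each $T$.

We also have, uniformly in $i$,
\[
\E_i=O_\infty(b^{-2})+O_\infty(e^{-\delta i}b^{-\delta}).
\]
On $\{i\leq s\leq i+1\}$ the second term accounts for $k$. The first comes from (\ref{approx}) after dilating the coordinates by $e^i$, since $s$ is even in $x$ and the dilated $x$ is comparable to $b^{-1}$.
On $Y_i\times\R^{p+1}$, Lemma \ref{models} gives $g_i=dt^2+e^{2t}\gamma_i'+O_\infty(e^{-2t})$ for $t\geq1$, where the $\gamma_i'$ have uniformly bounded geometry. So
(\ref{approx}) applies again. As $\delta<2$, the two estimates together give
\begin{equation}\label{error}
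|\nabla^l\E_i|\leq\varepsilon_{i,l}\,b^{-\delta},\qquad \varepsilon_{i,l}\to0\ \text{ as }i\to\infty.
\end{equation}

\smallskip
{\em The weights.} Choose $s_i\to\infty$, with $2s_i<i$, so slowly that $e^{2\delta s_i}\varepsilon_{i,l}\to0$ for each $l$. Define $\theta_i(s)$ by
\[
\theta_i=e^{-\delta s}\ \text{ for }s\leq s_i,\qquad (\log\theta_i)'=-\delta\,\chi(s/s_i-1).
\]
Put $\phi_i=b^{-\delta}\theta_i$ on $\{s\geq s_i\}$ and $\phi_i=x^\delta$ elsewhere. This function is smooth. For $s\geq2s_i$ the factor $\theta_i$ is a constant not less than
$e^{-2\delta s_i}$, so (\ref{error}) gives $\|\E_i\|_l\to0$.

Let us check that $(N_i,g_i,0,\phi_i)$ is admissible. Condition (A1) follows from the construction and Lemma \ref{models}. Let
\[
K_i=\{x\geq x_0\}\cup\{s\geq s_i,\ t\leq T\},
\]
the first set being a fixed compact subset of $X$. Outside $\{s\geq s_i\}$ we have $g_i=g$ and $\phi_i=x^\delta$, which is a barrier for $x<x_0$ if $x_0$ is small. On $\{s\geq s_i,\ t>T\}$,
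derivatives of $s$ and $\nu$ carry a factor $e^{-t}$. So for $T$ and $i$ large, $\rho$ is close to $1$ and $\phi_i^{-1}\Delta\phi_i$ is close to $-\delta(n-\delta)<-2$. This proves (A2).

At base points in $\{x\geq x_0\}$ the limit is $(X,g)$ with weight a multiple of $x^\delta$, and $g$ is nondegenerate. At the other points of $K_i$ the limits are weighted spaces as in
Proposition \ref{liouville}, with $\eta\leq\delta$. Note here that $\theta_i$ is constant wherever $\nu\neq1$. This proves (A3).

\smallskip
{\em Conclusion.} Proposition \ref{perturb} gives $\tilde g=g_i+h_i$ with $\ric(\tilde g)+n\tilde g=\frac12\Lie_W\tilde g$. The contracted Bianchi identity yields
$\Delta W+\ric(W)=0$. For large $i$ we have $\ric(\tilde g)<0$, and $W$ tends to zero at infinity. As in \cite{Bi}, the maximum principle for $|W|^2$ gives $W=0$.

For fixed $i$, the weight $\phi_i$ is comparable to the $\delta$-th power of a defining function. So $\tilde g$ is Poincar\'e--Einstein. It is nondegenerate by Lemma \ref{supest} applied to
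the perturbed sequence.
\end{proof}

\section{\bf From Einstein metrics to solitons}

\begin{thm}\label{cones}
Let $g$ be a nondegenerate Poincar\'e--Einstein metric on $X$, and let $\gamma$ represent its conformal infinity. There are a $C^\infty$-neighbourhood $\mathcal U$ of $\gamma$
and a constant $\Lambda_0$ with the following property. For all $\gamma'\in\mathcal U$ and $\Lambda\geq\Lambda_0$, the manifold $X$ carries a complete non-Einstein expanding gradient soliton asymptotic to the cone over
$(\partial X,\Lambda^2\gamma')$.
\end{thm}

\begin{proof}
It suffices to treat, for large $i$, arbitrary sequences $\gamma_i\to\gamma$ and $\Lambda_i\to\infty$.

\smallskip
{\em Existence.} Put $x=e^{-t}$ in (\ref{collar}). Let the collar contain $\{t\geq t_0\}$, and write $\chi_0=\chi(t-t_0)$. With $B$, $v$, $c_0$ as in Lemma \ref{cusp}, define
\[
c_0e^{T_i}=\Lambda_i,\qquad B_i(t)=e^{T_i}B(t-T_i),\qquad v_i(t)=v(t-T_i).
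\]
On $\{t\geq t_0\}$ put
\begin{gather*}
g_i=dt^2+\chi_0e^{2t}\gamma+(1-\chi_0)B_i^2\gamma_i+\chi(t-T_i)k,\\
df_i=(1-\chi_0)v_i\,dt,\qquad \phi_i=\big(\chi_0e^t+(1-\chi_0)B_i\big)^{-3/2}.
\end{gather*}
Extend these by $g$, a constant and $x^{3/2}$ respectively, and let $V_i$ be the $g_i$-gradient of $f_i$. Then $(g_i,V_i,\phi_i)\to(g,0,x^{3/2})$ smoothly on compact sets.

For $t\geq t_0+1$ the error $\E(g_i,V_i)$ has two sources. One is $\ric(\gamma_i)=O_\infty(B_i^{-2})$. The other is $k$, which is present only for $t\leq T_i+1$, where $B_i$ is comparable to $e^t$ and $v_i$ is bounded.
So $\E(g_i,V_i)=O_\infty(B_i^{-7/4})$ uniformly. Since the error tends to zero on compact sets and $3/2<7/4$, we get $\|\E(g_i,V_i)\|_l\to0$.

Lemma \ref{cusp} gives (A1); in particular $v_i\dot B_i/B_i\leq n$ and $v_i\leq CB_i$. The curvature of $g_i$ and the function $\phi_i^{-1}\Delta_{V_i}\phi_i$ differ from those of the model by $O(B_i^{-7/4})$.
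So (\ref{cuspbarrier}) gives (A2) for a fixed compact set. Nondegeneracy of $g$ gives (A3). By Proposition \ref{perturb} we obtain $\tilde g=g_i+h$ and $\tilde V=V_i+W$ with $\E(\tilde g,\tilde V)=0$.
From now on $i$ is large and fixed.

\smallskip
{\em The gradient property.} In this paragraph all operations refer to $\tilde g$. Write $\nabla_j\tilde V_k=R_{jk}+n\tilde g_{jk}+\omega_{jk}$, where $\omega=\frac12d\tilde V^\flat$, and let $R$ be the scalar curvature.
The Bianchi identity gives $\Delta\tilde V+\ric(\tilde V)=0$, that is, $\nabla^j\omega_{jk}=-\frac12\nabla_kR-R_{kj}\tilde V^j$. Combining this with the formula for $\nabla|\tilde V|^2$ yields
\begin{equation}\label{omega}
\nabla^j\omega_{jk}+\tilde V^j\omega_{jk}=n\tilde V_k-\tfrac12\nabla_k\big(R+|\tilde V|^2\big).
\end{equation}
Take the exterior derivative. As $\omega$ is closed, we get $\Delta_H\omega+\Lie_{\tilde V}\omega=2n\omega$, where $\Delta_H=-(dd^*+d^*d)$. Now
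\begin{align*}
\Delta_H\omega&=\Delta\omega+2\Rr\omega-\ric\circ\omega-\omega\circ\ric,\\
\Lie_{\tilde V}\omega&=\nabla_{\tilde V}\omega+\ric\circ\omega+\omega\circ\ric+2n\omega,
\end{align*}
the terms quadratic in $\omega$ having cancelled. Hence $P\omega=0$ for the operator $P$ of $(\tilde g,\tilde V)$.

Since $\tilde V^\flat=df_i+h(V_i,\cdot)+\tilde g(W,\cdot)$, we have $|\omega|\leq CB_i^{-1/2}$ near infinity. There both $B_i^{-1/2}$ and $\phi_i$ are barriers, so Lemma \ref{comparison} improves this to $|\omega|\leq C\phi_i$.
Lemma \ref{supest} for the perturbed sequence now gives $\omega=0$. By (\ref{omega}), $\tilde V$ is the gradient of $(R+|\tilde V|^2)/2n$.

\smallskip
{\em Asymptotics.} Shift $t$ to the coordinate $r$ of Lemma \ref{cusp}, and let $g_C=dr^2+r^2\Lambda_i^2\gamma_i$. Then $g_i$ is asymptotic to $g_C$ in the sense of \S0, while so far we only know that $h=O_\infty(r^{-3/2})$.
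Let $\Psi_\sigma$ be the dilation $r\mapsto\sigma r$, with $\sigma=(2n\tau)^{-1/2}$. On $\{1<r<4\}$, for small $\tau>0$, put
\[
G(\tau)=\sigma^{-2}\Psi_\sigma^*\tilde g,\qquad G_0(\tau)=\sigma^{-2}\Psi_\sigma^*g_i,\qquad U(\tau)=\sigma^2\Psi_\sigma^*(V_i-nr\partial_r).
\]
Both $G_0-g_C$ and $U$ are $O(\tau)$ in every spatial $C^l$ norm. The soliton equation becomes
\[
\partial_\tau G=-2\ric(G)+\Lie_{W(G,G_0)+U}\,G,
\]
where $W(G,G_0)$ is the DeTurck field. In coordinates this reads $\partial_\tau G=G^{jk}\partial_j\partial_kG+F$, where $F$ is a smooth function of position, $G$ and $\partial G$, with bounds uniform in $\tau$.

The $j$-th derivatives of $G-G_0$ are $O(\sigma^{j-3/2})$. Thus $G\to g_C$ as $\tau\to0$, and by interpolation $G$ is bounded in $C^{1,1/2}$. Applying (S) repeatedly to cut-offs of $G-g_C$ bounds $G$ in every $C^l$ on
$\{2\leq r\leq3\}$. The equation then bounds $\partial_\tau G$, so $G-g_C=O(\sigma^{-2})$ in every $C^l$. This says that $|\nabla^j(\tilde g-g_C)|=O(r^{-2-j})$.

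Finally, $\ric(\tilde g)$ tends to zero at infinity but is close to $-n\tilde g$ on a fixed compact set. So $\tilde g$ is not Einstein.
\end{proof}

\section{\bf Topology of the examples}

It remains to convert the pieces $M^\circ\times D^1$ of Theorem \ref{handles} into handles.

\begin{lemma}\label{walls}
There are closed hyperbolic $n$-manifolds $M$ of arbitrarily large injectivity radius with the following property. Attaching handles of index at most $n-1$ to $M^\circ\times D^1$, away from
$\partial M^\circ\times D^1$, produces $(D^n\times D^1)\,\#\,Z$, with $\partial M^\circ\times D^1$ corresponding to $S^{n-1}\times D^1$. Here $Z$ is closed and simply connected. For $n=3$ it is a connected sum of copies of $S^2\times S^2$.
\end{lemma}

\begin{proof}
Closed hyperbolic manifolds exist in every dimension, and each has a stably parallelisable finite cover \cite{Su}. By residual finiteness there are further covers $M$ of arbitrarily large injectivity radius. Their characteristic
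numbers vanish, so $M=\partial\Omega$ with $\Omega$ compact, connected and oriented \cite{W1}.

Decompose $\Omega$ with one $0$-handle and no $(n+1)$-handle. The $0$- and $1$-handles form a boundary connected sum of copies of $S^1\times D^n$. Replace these by copies of $D^2\times S^{n-1}$, which have the same boundary.
As $n-1\geq2$, we may therefore assume that $\Omega$ has no $1$-handles. Its double $Z=\Omega\cup(M\times D^1)\cup\Omega$ is then simply connected. For $n=3$ we choose $\Omega$ to consist of a $0$-handle and evenly framed $2$-handles. This is always possible, and
the double is then a connected sum of copies of $S^2\times S^2$ \cite[Chapter 5]{GS}.

Turning the decompositions upside down, $Z$ minus the two $0$-handles is obtained from $M\times D^1$ by attaching handles of index at most $n-1$. By general position they miss $D^n\times D^1$ for a small disc $D^n\subset M$.
The union of this tube and the two $0$-handles is a ball in $Z$. Removing the ball leaves $M^\circ\times D^1$ with the handles attached. The same operation on
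$S^{n+1}=D^{n+1}\cup(S^n\times D^1)\cup D^{n+1}$ leaves $D^n\times D^1$. So the result is $(D^n\times D^1)\,\#\,Z$, with the side boundaries identified as stated.
\end{proof}

We can now assemble the pieces.

\begin{thm}\label{mainthm}
Let $\bar X$ be a compact connected smooth manifold of dimension $n+1\geq4$ with non-empty boundary.
\begin{enumerate}
\item Suppose $\bar X$ has a handle decomposition with all handles of index at most $n-1$. Then $X$ carries a nondegenerate Poincar\'e--Einstein metric. Moreover there is a non-empty $C^\infty$-open set of metrics on $\partial X$,
closed under multiplication by constants $\geq1$, such that the cone over each of them is the asymptotic cone of a complete non-Einstein expanding gradient Ricci soliton on $X$.
\item For any $\bar X$ the same conclusions hold on $X\,\#\,Z$ for some closed simply connected manifold $Z$. In dimension four, $Z$ can be taken to be a connected sum of copies of $S^2\times S^2$.
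\end{enumerate}
\end{thm}

\begin{proof}
We may assume that there is one $0$-handle and no $(n+1)$-handle. Start with the hyperbolic metric on the $0$-handle and attach the other handles in turn. For a handle of index at most $n-1$, use Theorem \ref{handles}(1).

For a handle of index $n$, use Theorem \ref{handles}(2) with the manifolds of Lemma \ref{walls}. Then attach the handles provided by that lemma, using Theorem \ref{handles}(1). The effect is to attach the given
$n$-handle and to form an interior connected sum, which does not affect later attaching maps. This produces the Einstein metrics, and Theorem \ref{cones} produces the solitons.
\end{proof}

\begin{cor}
In dimension $n+1\geq4$, each of the following carries an infinite-dimensional family of asymptotically conical, non-Einstein, complete expanding gradient solitons, and also a Poincar\'e--Einstein metric:
\begin{enumerate}
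\item the total space of any vector bundle of rank at least two over any closed connected manifold;
\item if $n+1\geq5$, the interior of any compact connected $\bar X$ such that $\partial X$ is non-empty and connected and $\pi_1(\partial X)\to\pi_1(\bar X)$ is onto;
\item some connected manifold whose link at infinity is any prescribed non-empty null-cobordant closed $n$-manifold, connected or not;
\item some manifold with link $S^n$ and any prescribed finitely presented fundamental group.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), a handle decomposition of the base, which has dimension at most $n-1$, induces one of the disc bundle with the same indices. In (2), the pair $(\bar X,\partial X)$ is $1$-connected. In dimension at least five, Wall's theorem
\cite{W2} then gives a handle decomposition relative to $\partial X$ without $0$- and $1$-handles, and we use its dual.

For (3) and (4) apply Theorem \ref{mainthm}(2) to a connected null-cobordism, or to a punctured closed manifold with the given fundamental group. Solitons with non-isometric asymptotic cones are not isometric, so the families are infinite-dimensional.
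\end{proof}

\begin{rmk}
Our solitons have large links and are close to negative Einstein metrics on a large compact set. The theorem therefore says nothing about the small cones obtained for special products in \cite{NW}, or about the
existence problem with non-negative scalar curvature in \cite{BC}. We also leave open whether $Z$ is ever needed in dimension at least four, even for $S^3\times\R$.
\end{rmk}

We end by showing that in dimension three handles of index $n$, and bundles of rank one, can be obstructed. The computation is the self-similar case of the area estimates for minimal surfaces under Ricci flow
(cf.\ \cite{Ha}).

\begin{prop}\label{three}
An asymptotically conical expanding gradient soliton of dimension three has $\pi_2=0$. In particular there is none on $S^2\times\R$.
\end{prop}

\begin{proof}
Normalise so that $\ric+2g={\rm Hess}(f)$. Then $\Delta_{\nabla f}R=-2|\ric|^2-4R$. Since $R\to0$ at infinity, the minimum principle gives $R\geq-6$.

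For large $r_1$ the complement of $\{r>r_1\}$ is a compact deformation retract with convex boundary. If $\pi_2\neq0$, it contains an immersed minimal $2$-sphere $S$, by Meeks--Yau \cite{MY}. Let $N$, $A$ and $K_S$ be its unit normal,
second fundamental form and Gauss curvature. The Gauss equation gives
\begin{align*}
0=\int_S\Delta_Sf&=\int_S\big(R-\ric(N,N)+4\big)\\
&=\int_S\big(\tfrac12R+K_S+\tfrac12|A|^2+4\big)\geq4\pi+{\rm Area}(S),
\end{align*}
which is impossible.
\end{proof}

\begin{thebibliography}{BDGW}

\bibitem[An]{An} M. T. Anderson, {\em Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. {\bf 73} (2006), 219--261.

\bibitem[BC]{BC} R. H. Bamler and E. Chen, {\em Degree theory for 4-dimensional asymptotically conical gradient expanding solitons}, arXiv:2305.03154.

\bibitem[BCC]{BCC} R. H. Bamler, E. Chen and R. J. Conlon, {\em A non-K\"ahler expanding Ricci soliton with a K\"ahler tangent cone at infinity}, arXiv:2603.25082.

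\bibitem[Bi]{Bi} O. Biquard, {\em M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque {\bf 265} (2000).

\bibitem[Bo]{Bo} C. B\"ohm, {\em Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France {\bf 127} (1999), 135--177.

\bibitem[BDGW]{BDGW} M. Buzano, A. S. Dancer, M. Gallaugher and M. Wang, {\em Non-K\"ahler expanding Ricci solitons II}, arXiv:1311.5097.

\bibitem[CD]{CD} R. J. Conlon and A. Deruelle, {\em Expanding K\"ahler--Ricci solitons coming out of K\"ahler cones}, J. Differential Geom. {\bf 115} (2020), 303--365.

\bibitem[DW]{DW} A. S. Dancer and M. Y. Wang, {\em Non-K\"ahler expanding Ricci solitons}, arXiv:0810.2925.

\bibitem[De]{De} A. Deruelle, {\em Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. {\bf 26} (2016), 188--249.

\bibitem[FJ]{FJ} F. T. Farrell and L. E. Jones, {\em Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. {\bf 2} (1989), 899--908.

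\bibitem[GK]{GK} A. Gastel and M. Kronz, {\em A family of expanding Ricci solitons}, in Variational Problems in Riemannian Geometry, Birkh\"auser, 2004, 81--93.

\bibitem[GM]{GM} J. N. V. Gomes and M. A. M. Marrocos, {\em On a special class of gradient Ricci solitons}, arXiv:2603.26903.

\bibitem[GS]{GS} R. E. Gompf and A. I. Stipsicz, {\em 4-Manifolds and Kirby Calculus}, Amer. Math. Soc., 1999.

\bibitem[GL]{GL} C. R. Graham and J. M. Lee, {\em Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. {\bf 87} (1991), 186--225.

\bibitem[Ha]{Ha} R. S. Hamilton, {\em Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. {\bf 7} (1999), 695--729.

\bibitem[KP]{KP} N. V. Krylov and E. Priola, {\em Elliptic and parabolic second-order PDEs with growing coefficients}, Comm. Partial Differential Equations {\bf 35} (2010), 1--22.

\bibitem[Le]{Le} J. M. Lee, {\em Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. {\bf 183} (2006).

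\bibitem[Lo]{Lo} L. Lorenzi, {\em Optimal Schauder estimates for parabolic problems with data measurable with respect to time}, SIAM J. Math. Anal. {\bf 32} (2000), 588--615.

\bibitem[MP]{MP} R. Mazzeo and F. Pacard, {\em Maskit combinations of Poincar\'e--Einstein metrics}, arXiv:math/0211099.

\bibitem[MY]{MY} W. H. Meeks and S.-T. Yau, {\em Topology of three dimensional manifolds and the embedding problems in minimal surface theory}, Ann. of Math. {\bf 112} (1980), 441--484.

\bibitem[NW]{NW} J. Nienhaus and M. Wink, {\em New expanding Ricci solitons starting in dimension four}, arXiv:2307.16683.

\bibitem[On]{On} P. Ontaneda, {\em Riemannian hyperbolization}, Publ. Math. IH\'ES {\bf 131} (2020), 1--72.

\bibitem[Ra]{Ra} D. Ramos, {\em An asymptotically cusped three dimensional expanding gradient Ricci soliton}, arXiv:1211.4513.

\bibitem[SS]{SS} F. Schulze and M. Simon, {\em Expanding solitons with non-negative curvature operator coming out of cones}, Math. Z. {\bf 275} (2013), 625--639.

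\bibitem[Su]{Su} D. Sullivan, {\em Hyperbolic geometry and homeomorphisms}, in Geometric Topology, Academic Press, 1979, 543--555.

\bibitem[W1]{W1} C. T. C. Wall, {\em Determination of the cobordism ring}, Ann. of Math. {\bf 72} (1960), 292--311.

\bibitem[W2]{W2} C. T. C. Wall, {\em Geometrical connectivity I}, J. London Math. Soc. (2) {\bf 3} (1971), 597--604.

\end{thebibliography}

\end{document}
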